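# Monotonic local decay and large data scattering for the critical wave equation on black holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the defocusing energy-critical wave equation $\Box_g u=u^5$ outside a black hole, for data of finite energy, with no assumption of smallness, symmetry or weighted decay. On Schwarzschild spacetime every solution is global, decays locally and scatters, and its Strichartz norm is bounded explicitly in terms of its energy. The same bound, local decay and asymptotic linearity hold on Kerr spacetime for all data of energy at most $E$, when $|a|/M\le a_0(E)$. The proof combines a monotonic propagation observable with a count of the times at which the potential energy concentrates. It needs no profile decomposition and no information on the refocusing of null geodesics.

## Section 1

### 1. Introduction

Large solutions of defocusing wave equations are controlled through quantities that are monotonic along the flow. For
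$$\Box_g u=u^5 \tag{1.1}$$
on Minkowski space, the energy and dilation identities force the potential energy to decay, and scattering follows.

Outside a black hole there are two obstacles. The first is trapping: local decay must lose derivatives on the photon sphere. Soffer [Sof] developed monotonic propagation observables and used them to reduce this loss to a logarithm, for linear waves on Schwarzschild. But (1.1) is critical, and leaves no room for any loss. The second obstacle is rotation. On Kerr the conserved energy is not positive, and no classical multiplier is monotonic [Al]. The multipliers of the linear theory depend on frequency, so they do not respect the sign of the nonlinearity.

The aim of this paper is to prove local decay and scattering for large solutions of (1.1) in spite of these obstacles. There are three new steps.

1. On Kerr, the part of the Schwarzschild observable that lives near the photon sphere is applied to a time average of $u$. The rest is applied to $u$ itself. The sign of the nonlinearity is then lost only in an arbitrarily small term (Section 4).
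2. On a nearly flat region, the number of times at which the potential energy concentrates is bounded in terms of the energy (Section 5).
3. Energy may stay near the photon sphere for a long time, but such energy cannot concentrate in $L^6$ (Section 6).

## Section 2

### 2a. Notation and preliminaries

Equation (1.1) and its energy are scale invariant, so we take the mass to be $M=1$. Solutions are real valued, and the signature is $(-+++)$.

Let $g=g_a$ be the Kerr metric, with $|a|$ small. We use the coordinates $(t,r,\omega)$ of [Ta-To]. They are the Boyer–Lindquist coordinates for $r\ge5/2$ and are regular across the future event horizon. The slices $t=\text{const}$ are spacelike, and $\partial_t$ is Killing. We relabel $r$ by $O(a^2)$ in $r<5/2$, so that the horizon is $r=2$.

Put $x=r\omega$ and $\Sigma=\{|x|\ge2\}$. In the coordinates $(t,x)$, with $\mathbf m$ the Minkowski metric,
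$$\partial^k(g_0-\mathbf m)=O(r^{-1-k}),\qquad \partial^k(g_a-g_0)=O(|a|r^{-2-k}). \tag{2.1}$$
Let $\nabla$ be the Euclidean gradient, $\partial u=(u_t,\nabla u)$, and
$$e=\tfrac12|\partial u|^2+\tfrac16u^6,\qquad E(t)=\int_\Sigma e\,dx,\qquad S(T)=\|u\|_{L^5L^{10}([0,T]\times\Sigma)} .$$
We use freely the inequalities
$$\|u/r\|_2+\|u\|_6\lesssim\|\nabla u\|_2,\qquad \|u\|_{L^5L^{10}}^5\le\|u\|_{L^\infty L^6}\|u\|_{L^4L^{12}}^4. \tag{2.2}$$
Constants are uniform for small $a$. The symbol $\lesssim_A$ allows a constant that is **polynomial** in $A\ge1$.

We quote the linear theory in the following form.

**Theorem 2.1** ([Ta-To], [D-R2], [DRS], and [MMTT], [To] for the Strichartz norm). *Let $|a|$ be small and $\Box_gu=G$ on $[0,T]\times\Sigma$, with $u(0)\in L^6$. Put $Y=\|\partial u(0)\|_2+\|G\|_{L^1L^2}$. Then, uniformly in $T$,*
$$\|\partial u\|_{L^\infty L^2}+\|r^{-2}u\|_{L^2L^2}+\|r^{-1}u_r\|_{L^2L^2}+\|u\|_{L^4L^{12}}\lesssim Y. \tag{2.3}$$
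*For every $\delta>0$, if $|a|$ is small depending on $\delta$,*
$$\|r^{-1}\partial u\|_{L^2L^2(|r-3|\ge\delta)}\le C_\delta Y. \tag{2.4}$$

The case $G\ne0$ follows from the case $G=0$ by Duhamel's formula.

For questions local in time, we extend the lapse, shift and spatial metric smoothly to $|x|<2$. This gives a stationary metric on $\mathbb R\times\mathbb R^3$. Data on $\Sigma$ extend to $\mathbb R^3$ with comparable energy. By causality, the solution on $\Sigma$ for $t\ge0$ does not depend on these extensions.

On $[0,1]\times\mathbb R^3$ the first and last norms in (2.3) satisfy the same bound [Ta]. Hence the usual local theory holds in $C(\dot H^1\times L^2)\cap L^5L^{10}$:

- A solution continues, remains smooth if its data are smooth, and depends continuously on its data, as long as its $L^5L^{10}$ norm is finite.
- If the linear solution $w$ with the same data is small in $L^5L^{10}$, then
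$$\|\partial(u-w)\|_{L^\infty L^2}\lesssim\|w\|_{L^5L^{10}}^5. \tag{2.5}$$

All computations below are made for smooth solutions with compactly supported data. The general case follows by approximation, using Proposition 5.3.

### 2b. The results

**Theorem 2.2.** *There is an absolute constant $C$, and for every $E>0$ there is $a_0(E)>0$, with the following property. Let $|a|\le a_0(E)$ and $E(0)\le E$. Then (1.1) has a unique solution on $[0,\infty)\times\Sigma$ in the above class, and*
$$\sup_{t\ge0}E(t)\le CE(0),\qquad S(\infty)\le\exp\big(C(1+E)^C\big). \tag{2.6}$$
*The local energy $\int_{2\le r\le R}e\,dx$ tends to $0$ as $t\to\infty$, for every $R$. If $u^T$ is the linear solution with the same data as $u$ at time $T$, then*
$$\lim_{T\to\infty}\ \sup_{t\ge T}\|\partial(u-u^T)(t)\|_{L^2(\Sigma)}=0. \tag{2.7}$$

**Corollary 2.3.** *On Schwarzschild spacetime these conclusions hold for all data of finite energy. Moreover, there is a linear solution $u_+$ of finite $\partial_t$-energy such that the $\partial_t$-energy of $(u-u_+)(t)$ tends to zero.*

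**Remark.** The admissible rotation depends on $E$. Whether one $a_0$ serves for all energies is not decided here.

On Minkowski space, global existence is due to Grillakis [Gr] and Shatah–Struwe [Sh-St]. Decay and scattering were proved in [Ba-Sh], [Ba-G], and an exponential bound like (2.6) in [Tao]. For variable coefficients see [I-M], and [Lo-To], where local energy decay and the dilation identity give scattering on small perturbations of Minkowski space. Lafontaine and Laurent [L-L] recently obtained the first large data scattering theorem for the critical equation with trapped rays, outside two convex obstacles.

On black holes, (1.1) was treated for small data in [MMTT], [To]. Large data decay on Schwarzschild is known for subcritical powers: see [B-Sof], and [MWY] for smooth localized data and powers $p<5$. On Kerr, the cubic equation has global large solutions [Ni]. I know of no earlier large data decay theorem for the critical power on a black hole, nor for any power on a rotating black hole without symmetry.

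## Section 3

### 3. The propagation observable

In this section $a=0$. Currents of the kind used here are standard ([B-Sof], [B-St], [D-R1], [MMTT], [MWY]). We give an explicit one, because its form is needed in Section 4.

Let $\Theta=du\otimes du-\frac12g\,(\langle du,du\rangle+\frac13u^6)$. For a vector field $X$ and a function $w$, set
$$J[X,w]^\alpha=\Theta^\alpha{}_\beta X^\beta+wu\,\partial^\alpha u-\tfrac12u^2\partial^\alpha w .$$
For solutions of (1.1),
$$\operatorname{div}J[X,w]=\Theta^{\alpha\beta}X_{\alpha;\beta}+w\big(\langle du,du\rangle+u^6\big)-\tfrac12u^2\Box w. \tag{3.1}$$

Let $F=1-2/r$, and let $D$ be the derivative in the tortoise coordinate. In ingoing coordinates $(v,r)$ it is $D=\partial_v+F\partial_r$, which is smooth up to the horizon. For $f=f(r)$ put
$$w_f=\frac{F}{2r^2}(r^2f)',\qquad J_f=J[fD,w_f].$$
Since $\operatorname{div}(fD)=2w_f+2f/r^2$, formula (3.1) gives
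$$\operatorname{div}J_f=B_f(u)+\Big(\frac{2w_f}{3}-\frac f{3r^2}\Big)u^6, \tag{3.2}$$
where
$$B_f(u)=f'(Du)^2+\frac{f\,(r-3)}{r^4}|\nabla_\omega u|^2-\tfrac12(\Box w_f)u^2 .$$

For a current $J$, let $\mathcal M(t)$ be the integral of $g(J,n)$ over the slice at time $t$, where $n$ is the future unit normal. Let $\mathcal H$ be the corresponding flux through the horizon. Then
$$\mathcal M(T)+\mathcal H+\iint_{0\le t\le T}\operatorname{div}J=\mathcal M(0). \tag{3.3}$$

**Proposition 3.1.** *There is a current $J$ such that $\mathcal M(t)$ is comparable to $E(t)$, the density of $\mathcal H$ is comparable to $u_t^2+|\nabla_\omega u|^2+u^6$, and*
$$\operatorname{div}J\gtrsim(1-3/r)^2r^{-3}e+r^{-4}u^2. \tag{3.4}$$
*In particular, $\mathcal M$ decreases monotonically along every solution.*

*Proof.* From now on we fix
$$f=1-9/r^2 .$$
Then $w_f=F/r$ and $-\frac12\Box w_f=(3r-8)r^{-5}$. Let $Z=3r^{-4}u^2D$, so that
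$$\operatorname{div}Z=6r^{-4}uDu+(18-6r)r^{-6}u^2 .$$
Therefore
$$\begin{aligned}\operatorname{div}(J_f+Z)={}&\frac{18}{r^5}\Big(rDu+\frac u6\Big)^2+\Big(3r+\frac{18}r-\frac{29}2\Big)\frac{u^2}{r^5}\\&+\frac{f\,(r-3)}{r^4}|\nabla_\omega u|^2+\frac{2r-4-f}{3r^2}\,u^6 .\end{aligned}$$
We have $3r+18/r\ge6\sqrt6>29/2$, and $2r-4-f>0$ for $r\ge2$. So this expression controls
$$r^{-3}(Du)^2+(r-3)^2r^{-5}|\nabla_\omega u|^2+r^{-4}u^2+r^{-1}u^6. \tag{3.5}$$

Next let $\ell=-F(r-3)^2r^{-5}$. By (3.1), $\operatorname{div}J[0,\ell]$ equals $(r-3)^2r^{-5}u_t^2$, up to terms bounded by (3.5).

Near the horizon we use the red-shift field of [D-R1]. In ingoing coordinates let
$$V=2(r-2)\partial_v-(2r-3)\partial_r,$$
cut off smoothly to $r<5/2$. At $r=2$,
$$\operatorname{div}J[V,0]=\tfrac14u_r^2+u_ru_v+2u_v^2+\tfrac14|\nabla_\omega u|^2+\tfrac12u^6\gtrsim e .$$
Thus (3.4) holds for
$$J=C_1J[\partial_t,0]+J_f+Z+c_1J[0,\ell]+c_2J[V,0],\qquad 0<c_2\ll c_1\ll1, \tag{3.6}$$
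whatever the value of $C_1$.

On the horizon $D=\partial_t$ and $w_f=\ell=0$. The flux density there is a constant multiple of $(C_1+f(2))u_t^2+\frac{c_2}2(\frac14|\nabla_\omega u|^2+\frac13u^6)$.

On a slice, the fluxes of $J_f$, $Z$ and $J[0,\ell]$ are bounded by a multiple of the $\partial_t$-energy. This follows because $\partial_t\pm D$ are causal, and from Hardy's inequality $\int_2^\infty u^2dr\le4\int_2^\infty(r-2)^2u_r^2dr$. Finally, $\frac12C_1\partial_t+c_2V$ is uniformly timelike for large $C_1$. Taking $C_1$ large completes the proof. ∎

## Section 4

### 4. Adding rotation

On Kerr we form the currents with the metric $g_a$, keeping the vector fields and functions of Section 3. The symbol $B_f$ still denotes the Schwarzschild expression. Put
$$b_\delta(t)=\int_{\Sigma\cap\{|r-3|\ge\delta\}}\Big((1-3/r)^2r^{-3}e+r^{-4}u^2\Big)dx .$$

**Proposition 4.1.** *There is an absolute constant $C_0$ with the following property. For all $\delta,\varepsilon>0$, if $|a|$ is small depending on $\delta$ and $\varepsilon$, every solution on $[0,T]$ satisfies*
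$$\sup_{[0,T]}E(t)+\int_0^Tb_\delta\,dt\le C_0E(0)+\varepsilon S(T)^{10}. \tag{4.1}$$

Currents that degenerate near the trapped set, at the price of lower order errors, appear in [DHRT]. Here those errors have large coefficients. The point of the proof is that their total negative contribution is small.

*Proof.* We may decrease $\delta$, so it suffices to treat $b_{4\delta}$. Let $Y=E(0)^{1/2}+S(T)^5$. Then (2.3) and (2.4) hold for $u$ with this $Y$.

Let $\mathcal S=\{|r-3|\le2\delta\}$. The one dimensional Sobolev inequality in $r$ gives
$$\|u\|_{L^\infty L^2(\mathcal S)}+\|u\|_{L^2L^2(\mathcal S)}\lesssim\delta^{1/2}Y. \tag{4.2}$$
Let $\chi_\delta=\chi((r-3)/\delta)$, where $\chi$ is even, equals $1$ on $[0,1]$, decreases on $[1,2]$ and vanishes beyond. Write
$$f=f_0+f_1,\qquad f_0=\chi_\delta f .$$

*Step 1: the current away from the photon sphere.* In (3.6) replace $f$ by $f_1$, and $\ell$ by $(1-\chi_{2\delta})\ell$. The second derivatives of the latter function are bounded uniformly in $\delta$. So $c_1,c_2$ can be chosen independently of $\delta$, and for $a=0$ the divergence is nonnegative outside $\mathcal S$ and satisfies (3.4) for $|r-3|\ge4\delta$.

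Since $-\chi_\delta'f\ge0$, we have
$$f_1'\ge0,\qquad f_1\,(r-3)\ge0,\qquad w_{f_1}\ge(1-\chi_\delta)w_f .$$
Thus the coefficient of $u^6$ in (3.2) is nonnegative for $f_1$. On $\mathcal S$ the divergence is therefore at least $B_{f_1}(u)-C(u^2+|uu_r|)$.

Now let $a\neq0$. The Killing part of the current still has zero divergence. By (2.1), the rest of the divergence changes by at most
$$C_\delta|a|\big(r^{-3}|\partial u|^2\,1_{|r-3|\ge\delta}+r^{-3}u_r^2+r^{-4}u^2+r^{-3}u^6\big).$$
The integral of this is at most $C_\delta|a|Y^2$, by (2.3), (2.4) and $\iint r^{-1}u^6\le S^5\|u/r\|_{L^\infty L^2}$.

The flux $\mathcal M$ remains comparable to $E$, uniformly in $\delta$. Indeed $w_{f_1}$ is uniformly bounded, and near $r=3$ the gradient of a function of $r$ is tangent to the slices.

The flux through a null hypersurface contains only tangential derivatives. So the density of $\mathcal H$ changes by $O(|a|)(u_t^2+|\nabla_\omega u|^2+u^6+u^2)$. The first three terms are absorbed. The last contributes $O(|a|Y^2)$ by the trace inequality.

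From (3.3) and (4.2) we obtain
$$c\Big(E(T)+\int_0^Tb_{4\delta}\Big)+\int_0^T\!\!\int_{\mathcal S}B_{f_1}(u)\le CE(0)+(C\delta^{1/2}+C_\delta|a|)Y^2. \tag{4.3}$$

*Step 2: averaging in time.* For $0<h<1$ and $0\le t\le T-h$, let
$$\bar u(t)=\frac1h\int_0^hu(t+s)\,ds .$$
Integrals involving $\bar u$ are taken over this time interval, and are zero if it is empty.

The derivative terms of $B_{f_1}$ form a nonnegative quadratic form with time independent coefficients. By Jensen's inequality, their integral for $\bar u$ is at most their integral for $u$. The remaining term is supported in $|r-3|\ge\delta$, and on that part of $\mathcal S$ we have $\|u-\bar u\|_{L^2L^2}\le C_\delta hY$ by (2.4). Hence
$$\iint_{\mathcal S}B_{f_1}(u)\ge\iint_{\mathcal S}B_{f_1}(\bar u)-C_\delta hY^2\ge-\iint B_{f_0}(\bar u)-C_\delta hY^2. \tag{4.4}$$
The last inequality holds because $B_{f_0}+B_{f_1}=B_f\ge0$ near $r=3$.

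*Step 3: the current at the photon sphere.* The metric is stationary, so $\Box_g\bar u=\overline{u^5}$, and this has $L^1L^2$ norm at most $Y$. Also $\bar u_t=h^{-1}(u(t+h)-u(t))$, which (2.3) bounds in $L^2L^2$ near $r=3$.

The matrix $(g^{ij})$ is positive definite near $r=3$. Multiplying the equation of $\bar u$ by $\bar u$ and the square of a fixed cutoff, we get
$$\iint_{|r-3|\le1/4}(|\partial\bar u|^2+\bar u^2)\lesssim h^{-2}Y^2. \tag{4.5}$$

Apply the quadratic part of $J_{f_0}$ to $\bar u$. Its divergence is
$$B_{f_0}(\bar u)+\overline{u^5}\,(f_0D\bar u+w_{f_0}\bar u)+O(C_\delta|a|)(|\partial\bar u|^2+\bar u^2)1_{\mathcal S}.$$
Here $f_0=O(\delta)$ and $w_{f_0}=O(1)$, and both are supported in $\mathcal S$. By (4.2), the source term and the fluxes through the two slices contribute $O(\delta^{1/2}Y^2)$. With (4.5) this gives
$$\Big|\iint B_{f_0}(\bar u)\Big|\le(C\delta^{1/2}+C_\delta|a|h^{-2})Y^2. \tag{4.6}$$

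By (4.3), (4.4) and (4.6), the total error is $(C\delta^{1/2}+C_\delta h+C_\delta|a|h^{-2})Y^2$. Choose first $\delta$, then $h$, then $a$ small. Applying the result on all subintervals $[0,T']$ gives (4.1). ∎

At large distances the weight can be improved in the usual way.

**Lemma 4.2.** *Suppose that $\sup_{[0,T]}E+\int_0^Tb_\delta\le A$ for some $\delta\le1$. Then, uniformly in $R\ge10$,*
$$\frac1R\int_0^T\!\!\int_{R\le r\le2R}(e+R^{-2}u^2)\,dx\,dt\lesssim A. \tag{4.7}$$

*Proof.* Use (3.2) with the function $r/(r+R)$, cut off smoothly in $4\le r\le5$ so that it vanishes for $r\le4$. The corresponding $w$ satisfies, for $r\ge5$,
$$-\Box w=\frac1r\Big(\frac R{(r+R)^3}+\frac{3R^2}{(r+R)^4}\Big)+O(r^{-4}).$$
The other coefficients in (3.2) are nonnegative there. The errors from the cutoff, from the $O(r^{-4})$ term and from (2.1) are bounded by $C\int b_\delta$. The fluxes are $O(A)$.

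This proves (4.7) on $R/2\le r\le4R$ for all terms except $u_t^2$. For that term use (3.1) with $X=0$ and $w$ equal to $-R^{-1}$ times a bump function of $r/R$. ∎

## Section 5

### 5. Counting concentrations

Dividing time into intervals of equal Strichartz norm, and selecting a lacunary family of them, goes back to Bourgain [Bo]. The estimate on a cone is a version of those in [Sh-St], [Ba-Sh], [Tao]. Here the two are combined directly, with no induction on the energy. This makes the argument stable under perturbations of the metric.

**Lemma 5.1.** *Let $v$ be a function on $I\times\mathbb R^3$ with*
$$\|\nabla v\|_{L^\infty L^2}+\|v\|_{L^4L^{12}}\le A,\qquad\|v\|_{L^5L^{10}}\ge\tfrac12 .$$
*Then there are an interior time $t\in I$ and a ball $B$ of radius $K|I|$ with $\int_Bv(t)^6\ge c$. Here $K,c^{-1}\lesssim_A1$.*

*Proof.* Tile $\mathbb R^3$ by cubes $Q$ of side $s=K|I|$. Let $v_s$ be equal on each cube to the mean of $v$. Since $\|v_s\|_{10}\le s^{-1/5}\|v\|_6$, we can choose $K$ so that $\|v_s\|_{L^5L^{10}}\le1/4$. By (2.2), $\|(v-v_s)(t)\|_6\gtrsim A^{-4}$ at some interior time. The Poincaré–Sobolev inequality gives
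$$\|v-v_s\|_6^6\lesssim\sup_Q\|v\|_{L^6(Q)}^4\sum_Q\|\nabla v\|_{L^2(Q)}^2 ,$$
and the lemma follows. ∎

**Proposition 5.2** (Counting lemma). *Given $A,K\ge1$ and $0<c\le1$, there are $\varepsilon_0>0$ and $N_0$ with the following property. Both $\varepsilon_0^{-1}$ and $\log N_0$ are bounded by polynomials in $A,K,c^{-1}$.*

*Let $g$ be a smooth metric on $I\times O$, with $O\subset\mathbb R^3$ open and $|g-\mathbf m|\le\varepsilon_0$. Let $\chi(x)$ be smooth and supported in $O$, with $0\le\chi\le1$. Let $u$ solve (1.1), and put*
$$\beta(t)=\|\nabla\chi\|_\infty\Big(\int_{\operatorname{supp}\nabla\chi}e+\|u\|^2_{L^6(\operatorname{supp}\nabla\chi)}\Big)+\int\chi|\partial g|\,e .$$
*Assume that $\sup_I\int_Oe\le A$ and $\int_I\beta\le A$. Let $I_j\subset I$ be disjoint open intervals, and suppose that there are $t_j\in I_j$ and $x_j$ with*
$$\int_{|x-x_j|\le K|I_j|}\chi\,u(t_j)^6\,dx\ge c .$$
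*Then there are at most $N_0$ such intervals.*

*Proof.* Put $\gamma=|\det g|^{1/2}$. In coordinates,
$$\partial_\alpha(\gamma\Theta^\alpha{}_\beta)=O(|\partial g|e).$$
The energy current $P^\alpha=-\gamma\Theta^\alpha{}_0$ satisfies $P^0=e+O(\varepsilon_0e)$ and $P^i=-u_t\partial_iu+O(\varepsilon_0e)$.

Let $\kappa$ be a large constant multiple of $\varepsilon_0$, and let $r_j=K|I_j|$. We attach to each $j$ the cone
$$\Gamma_j=\{t\ge t_j,\ |x-x_j|\le(1+\kappa)(t-t_j+r_j)\}.$$

*Step 1: decay in one cone.* Translate so that $x_j=0$, and use $\tau=t-t_j+r_j$ as the time variable. Let $D_\tau$ be the section of $\Gamma_j$. The density of the energy flux into the cone is
$$(1+\kappa)P^0-P^r\gtrsim\varphi:=(u_t+u_r)^2+u^6+\kappa e. \tag{5.1}$$
The energy identity for $\chi P$ shows that the measure
$$d\mu=\Big(\beta+\int_{\partial D_\tau}\chi\varphi\Big)d\tau$$
has total mass $O(A)$. Let $[\tau_0,\tau_1]$ be an interval of $\mu$-measure at most $\theta\le1$. We claim that
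$$p(\tau):=\int_{D_\tau}\chi u^6\lesssim_A\big(\tau_0/\tau+\theta^{1/3}+\kappa\big)^{1/2},\qquad\tau_0\le\tau\le\tau_1. \tag{5.2}$$

Let $X=\tau\partial_\tau+x\cdot\nabla$ and $Q^\alpha=-\gamma(\Theta^\alpha{}_\beta X^\beta+u\partial^\alpha u)$. Since $\Theta^\alpha{}_\alpha=-\langle du,du\rangle-\frac23u^6$,
$$\partial_\alpha Q^\alpha=-\tfrac13\gamma u^6+O(\tau|\partial g|e).$$
By Hölder's inequality $\int_{D_\tau}|\nabla\chi||Q|\lesssim\tau\beta$. So $\int_{D_\tau}\partial_\alpha(\chi Q^\alpha)\le C\tau\beta$.

On the lateral boundary, the conormal $\nu=(1+\kappa,-x/|x|)$ annihilates $X$. Hence
$$|\nu_\alpha Q^\alpha|=\gamma\,|\nu_\alpha\partial^\alpha u|\,|Xu+u|\lesssim\tau\varphi+|u|\varphi^{1/2}.$$
By Hölder's inequality again,
$$\int_{\tau_0}^\tau\!\int_{\partial D_s}\chi u^2\lesssim\tau^2\theta^{1/3}. \tag{5.3}$$
Finally, $Q^0=\tau e+u_t\,x\cdot\nabla u+uu_t+O(\varepsilon_0)(\tau e+|u||\partial u|)$, and $|x|\le(1+\kappa)\tau$. Integration over the cone between $\tau_0$ and $\tau$ therefore gives
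$$\frac\tau6p(\tau)+\int_{D_\tau}\chi uu_t\lesssim_A\tau_0+\tau(\theta^{2/3}+\kappa). \tag{5.4}$$

Drop $p$ in (5.4), integrate in $\tau$, and use (5.3). We find
$$\int_{D_\tau}\chi u^2\lesssim_A\tau_0\tau+\tau^2(\theta^{1/3}+\kappa).$$
By Cauchy–Schwarz this bounds $|\int_{D_\tau}\chi uu_t|$. Returning to (5.4), we obtain (5.2).

Now let $\eta>0$. Take $\theta$ and $\varepsilon_0$ small, and divide the range of $\tau$ into $O(A/\theta)$ intervals of $\mu$-measure at most $\theta$. By (5.2),
$$\{\tau:p(\tau)>\eta\}\ \text{ is covered by $N$ intervals of the form }[\tau_0,\Lambda\tau_0]. \tag{5.5}$$
Here $N$, $\Lambda$ and $\varepsilon_0^{-1}$ are polynomial in $A$ and $\eta^{-1}$.

*Step 2: a lacunary family.* Suppose there are more than $N_0$ intervals, and keep finitely many of them, still more than $N_0$. Divide the convex hull of the times $t_j$, of length $d$ say, into $30$ equal parts. Choose a part that contains the most times. One of the two extreme times is at distance at least $d/3$ from that part. Record it, and repeat the procedure with the times in the chosen part.

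After at least $\log_{30}N_0$ steps, a single time $t_*$ remains. At least half of the recorded times lie on one side of $t_*$. The hypotheses are invariant under time reversal. So we may relabel and assume that
$$d_k:=t_k-t_*>0,\qquad d_{k+1}\ge10\,d_k,$$
for a family indexed by $1\le k\le L$, with $L\ge\frac12\log_{30}N_0$.

The intervals are disjoint, so $|I_j|\le d_{j+1}$ for $j<L$. Thus, for $k>j$,
$$0.9\,d_k\le t_k-t_j+r_j\le(K+1)d_k .$$
Say that $j$ *excludes* $k>j$ if the section of $\Gamma_j$ at time $t_k$ carries $\int\chi u^6>\eta$. By (5.5), each $j$ excludes at most $N'=CN\log(2K\Lambda)$ indices. If $L\ge m(N'+1)$, we can therefore select $j_1<\dots<j_m$, none of which excludes a later one.

*Step 3: each cone removes energy.* Take $\eta=c/(2m)$. Let $\mathcal E(t)$ be the integral of $\chi P^0$ over the complement of $\Gamma_{j_1}\cup\dots\cup\Gamma_{j_m}$ at time $t$.

Between the selected times, $\mathcal E'\le C\beta$ by (5.1). At each selected time a new ball is removed. The part of this ball outside the earlier cones carries $\int\chi u^6\ge c-m\eta=c/2$. Since $P^0\ge u^6/12$, the function $\mathcal E$ drops by at least $c/24$.

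As $0\le\mathcal E\lesssim A$, it follows that $m\le C_2A/c$, with $C_2$ absolute. Choose $m=\lfloor C_2A/c\rfloor+1$, then $\eta$ and $\varepsilon_0$ as above, and $N_0=30^{2m(N'+1)}$. This gives a contradiction. ∎

**Proposition 5.3.** *For the extended metric, a solution on $[0,T]\times\mathbb R^3$ with $T\le1$ and initial energy at most $A$ satisfies*
$$\|u\|_{L^5L^{10}}\le\exp(CA^C).$$
*In particular, all solutions of finite energy are global.*

*Proof.* Gronwall's inequality for $J[n,0]$ bounds the energy by $CA$. Divide $[0,T]$ into intervals $I_j$ on which the $L^5L^{10}$ norm equals $1$, and one remainder. On each $I_j$ the $L^4L^{12}$ norm is $\lesssim_A1$. So Lemma 5.1 gives a time and a ball for each $I_j$.

By (2.1), Proposition 5.2 applies in $r>R/2$ if $R=C/\varepsilon_0$. We use a cutoff that vanishes for $r\le R$ and equals $1$ for $r\ge2R$.

Near any point of $[0,1]\times\{r\le2R+1\}$, a uniformly bounded linear change of coordinates makes $g=\mathbf m$ at that point and preserves the slices. Proposition 5.2 then applies in a spacetime box of size $\sigma=\varepsilon_0/C$, with a spatial cutoff at scale $\sigma$. Indeed $\beta\lesssim A/\sigma$ during a time $\sigma$, so $\int\beta\lesssim A$ independently of $\sigma$.

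Polynomially many such boxes have inner halves covering the compact region. Only polynomially many intervals have $K|I_j|\ge\sigma/C$. Each of the other intervals, together with its ball, lies in a region where one of the cutoffs equals $1$. The number of intervals is therefore at most $\exp(CA^C)$. ∎

## Section 6

### 6. Local decay at the photon sphere

The quantity $b_\delta$ does not see the energy at $r=3$. It still controls the potential energy there, pointwise in time.

**Proposition 6.1.** *Given $A\ge1$, $R\ge10$ and $0<\eta<1$, there is $\delta>0$, with $\delta^{-1}$ polynomial in $A,R,\eta^{-1}$, such that the following holds. If $|a|\le\delta$ and*
$$\sup_{|t-t_0|\le1}E(t)\le A,\qquad\int_{t_0-1}^{t_0+1}b_\delta\,dt\le\delta^4,$$
*then $\|u(t_0)\|_{L^6(2\le r\le R)}\le\eta$.*

*Proof.* Take $\delta\le R^{-4}$. On the time interval $|t-t_0|\le1$ we then have
$$\iint_{|r-3|\ge\delta,\ r\le2R}e\lesssim\delta,\qquad\iint_{2\le r\le4}\big(|r-3|\,e+u^2\big)\lesssim_A\delta. \tag{6.1}$$
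For the second bound we used $\|u(t)\|_{L^2(|r-3|\le\delta)}^2\lesssim\delta A$.

The current $J[n,0]$ has divergence $O(e)$ and nonnegative flux through the horizon. Multiply it by a cutoff in $t$ and $r$, and use (6.1). This gives
$$\int_{|r-3|\ge1/8,\ r\le R}e(t_0)\lesssim\delta .$$
It remains to treat $|r-3|\le1/8$.

*Step 1: the radial derivative is small on average.* For $|r-3|\le1/4$, formula (3.2) gives
$$\operatorname{div}J_f\ge c(u_r^2+u^6)-C|a|(e+u^2).$$
Near $r=3$, the time component of $J_f$ is $O(|r-3|e+|u||\partial u|)$. Multiply $J_f$ by fixed cutoffs in $t$ and $r$ and integrate. By (6.1),
$$\int_{|t-t_0|\le1/2}\int_{|r-3|\le1/4}(u_r^2+u^6)\lesssim_A\delta^{1/2}. \tag{6.2}$$

*Step 2: at one time, the data oscillate only along the sphere.* Let $\zeta(r)$ equal $1$ for $|r-3|\le1/6$ and vanish for $|r-3|\ge1/5$. Let $\{\chi_i\}$ be a finite partition of unity on $S^2$, subordinate to coordinate charts.

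In coordinates $y=(r,y_2,y_3)$, the principal part of $|g^{tt}|^{-1}\Box_g$ is
$$\mathcal L=-\partial_t^2+2b^k\partial_k\partial_t+c^{kl}\partial_k\partial_l ,$$
with $(c^{kl})$ positive definite. Extend the coefficients smoothly to $y\in\mathbb R^3$, keeping this positivity and making them constant outside a compact set. Let
$$\Pi=\partial_r(1-\Delta_y)^{-1/2},\qquad z_i=\Pi(\chi_i\zeta u).$$
The operator $\Pi$ is bounded on $L^q$ for $1<q<\infty$. Its commutators with the coefficients have order $-1$. Hence
$$\mathcal Lz_i=\Pi\big(|g^{tt}|^{-1}\chi_i\zeta u^5\big)+G_i,\qquad\|G_i(t)\|_2\lesssim_A1. \tag{6.3}$$
Also $\|z_i\|_2\le\|\chi_i\zeta u\|_2$ and $\|z_i\|_{H^1}=\|\partial_r(\chi_i\zeta u)\|_2$.

Let $\tau>0$ be small. Let $\vartheta(t)$ be a bump function adapted to $[t_0-\tau,t_0]$. Multiply (6.3) by $\vartheta^2z_i$ and integrate by parts. By duality between $L^{6/5}$ and $L^6$, the nonlinear term is bounded by the integral of $u^6$ in (6.2). Using (6.1) and (6.2), we get
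$$\sum_i\int\vartheta^2\big(\|\partial_tz_i\|_2^2+\|z_i\|_{H^1}^2\big)dt\lesssim_A\tau^{-2}\delta^{1/2}.$$
So, if $\delta\le\tau^{10}$, there is $t_1\in[t_0-\tau,t_0]$ with
$$\sum_i\big(\|\partial_tz_i(t_1)\|_2+\|z_i(t_1)\|_{H^1}\big)\lesssim_A\tau. \tag{6.4}$$

*Step 3: such data evolve almost linearly.* Let $w$ be the linear solution with data $\zeta\cdot(u,u_t)$ at time $t_1$. For small $\tau$ it is supported in $|r-3|\le1/4$ on $[t_1,t_0]$.

The function $\Pi(\chi_iw)$ has the same data as $z_i$ at $t_1$. As in (6.3), $\|\mathcal L\Pi(\chi_iw)\|_2\lesssim_A1$. The energy inequality for $\mathcal L$ and (6.4) give
$$\|\partial_r(\chi_iw)(t)\|_2\lesssim_A\tau,\qquad t_1\le t\le t_0 .$$
The anisotropic Sobolev inequality $\|v\|_6^3\lesssim\prod_{k=1}^3\|\partial_kv\|_2$ now yields $\|w\|_{L^\infty L^6}\lesssim_A\tau^{1/3}$. By (2.2) and the local Strichartz estimate, $\|w\|_{L^5L^{10}}^5\lesssim_A\tau^{1/3}$.

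By (2.5), the nonlinear solution with the same data also has $L^\infty L^6$ norm $\lesssim_A\tau^{1/3}$. By finite speed of propagation, it equals $u$ on $|r-3|\le1/8$ at time $t_0$. Choose first $\tau$ and then $\delta$ small. ∎

## Section 7

### 7. Application: global bounds and scattering

*Proof of Theorem 2.2.* Global existence is given by Proposition 5.3. Let $A=C_0E+1$.

We first show that there are $\delta>0$ and $S_0\le\exp(CA^C)$, depending only on $A$, such that for $|a|\le\delta$,
$$\sup_{[0,T]}E(t)+\int_0^Tb_\delta\le A\quad\Longrightarrow\quad S(T)\le S_0. \tag{7.1}$$

Assume the left side of (7.1). On an interval $I$ with $\|u\|_{L^5L^{10}(I\times\Sigma)}=1$, Theorem 2.1 gives $\|u\|_{L^4L^{12}}\lesssim_A1$. We fix the constants in the following order.

1. Choose $\eta$ so that, on such an interval, $\|u\|_{L^\infty L^6}\le\eta$ on a spatial region implies $\|u\|_{L^5L^{10}}\le1/2$ on that region. This is possible by (2.2).
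2. Take $c,K$ from Lemma 5.1, for the product of $u$ with a cutoff at any scale $R\ge10$. By Hardy's inequality they do not depend on $R$.
3. Take $\varepsilon_0,N_0$ from Proposition 5.2, with $CA$ in place of $A$. Put $R=C/\varepsilon_0$.
4. Take $\delta$ from Proposition 6.1, with $4R$ in place of $R$.

Call $t_0\in[1,T-1]$ *good* if $\int_{t_0-1}^{t_0+1}b_\delta\le\delta^4$. All other times in $[0,T]$ are covered by $O(A\delta^{-4})$ unit intervals. On each of these, Proposition 5.3 bounds the $L^5L^{10}$ norm by $\exp(CA^C)$.

The rest of $[0,T]$ consists of $O(A\delta^{-4})$ intervals of good times. Divide each of them into intervals $I_j$ of $L^5L^{10}$ norm $1$, and one remainder.

By Proposition 6.1, $\|u\|_{L^5L^{10}(I_j\times\{r\le4R\})}\le1/2$. Multiply $u$ by a cutoff that vanishes for $r\le2R$ and equals $1$ for $r\ge4R$, and apply Lemma 5.1. We obtain $t_j\in I_j$ and a ball $B_j$ of radius $K|I_j|$ with
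$$\int_{B_j\cap\{r\ge2R\}}u(t_j)^6\ge c .$$

Now apply Proposition 5.2 on $[0,T]\times\{r>R/2\}$, with $\chi=0$ for $r\le R$ and $\chi=1$ for $r\ge2R$. By (2.1) and the Sobolev inequality on the annulus,
$$\beta\lesssim\frac1R\int_{R\le r\le2R}(e+R^{-2}u^2)+\int_{r\ge R}r^{-2}e .$$
Lemma 4.2 and a dyadic summation give $\int_0^T\beta\lesssim A$, uniformly in $R$. So there are at most $N_0$ intervals $I_j$. All parameters except $N_0$ are polynomial in $A$, and so is $\log N_0$. This proves (7.1).

Put $S_*=S_0+1$. Choose $a_0(E)\le\delta$ so that Proposition 4.1 holds with this $\delta$ and $\varepsilon=S_*^{-10}$. If $S(T)\le S_*$, then (4.1) gives the left side of (7.1), and therefore $S(T)\le S_0$. By continuity in $T$, we conclude that $S(\infty)\le S_0$.

If $E(0)$ is below an absolute constant, (2.2) and (2.3) give $S(\infty)\lesssim E(0)^{1/2}$. Thus in all cases $\varepsilon S(\infty)^{10}\lesssim E(0)$, and (4.1) completes the proof of (2.6).

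Since $u^5\in L^1L^2([0,\infty)\times\Sigma)$, estimate (2.3) applied to $u-u^T$ gives (2.7).

By (2.7), it is enough to prove local energy decay for a linear solution $w$. By (2.3) we may take its data smooth and compactly supported. Apply (2.3) to $w$ and $w_t$. The argument for (4.5) shows that $\partial w\in L^2L^2$ near $r=3$, and (2.4) covers the rest of any compact region. The local energy is thus integrable in time. The local energy inequality for $J[n,0]$ then shows that it tends to zero. ∎

*Proof of Corollary 2.3.* The value $a=0$ is admissible for every $E$, so only the last assertion needs proof.

The linear $\partial_t$-energy is comparable to
$$\int_\Sigma\big(u_t^2+Fu_r^2+r^{-2}|\nabla_\omega u|^2\big)dx .$$
Let $\mathcal X$ be the completion, in this norm, of the smooth data with compact support in $r>2$. Since $F$ vanishes linearly at $r=2$, a logarithmic cutoff shows that $\mathcal X$ contains all data of finite energy. The forward linear evolution $U(t)$ is a contraction semigroup on $\mathcal X$.

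If data with compact support in $r>2$ are evolved backward for a time $s$, the solution stays away from the horizon, and its $\partial_t$-energy is conserved. This defines isometries $W(s)$ of $\mathcal X$ with $U(s)W(s)=1$.

The Duhamel source $\mathbf G(s)=(0,u(s)^5/g^{tt})$ belongs to $L^1([0,\infty);\mathcal X)$. With $\mathbf u=(u,u_t)$, put
$$\mathbf u_+=\mathbf u(0)+\int_0^\infty W(s)\mathbf G(s)\,ds .$$
For $s\le t$ we have $U(t)W(s)=U(t-s)$. Hence
$$\|U(t)\mathbf u_+-\mathbf u(t)\|_{\mathcal X}\le\int_t^\infty\|\mathbf G(s)\|_{\mathcal X}\,ds\longrightarrow0 .\qquad ∎$$
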